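# Complete classification and exact multiplicity of solutions with an isolated singularity to the fractional Lane–Emden equation in a ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all nonnegative solutions of
$$(-\Delta)^\alpha u=u^p\ \text{ in } B\setminus\{0\},\qquad u=0\ \text{ in }\mathbb R^N\setminus B,$$
where $B$ is the unit ball, $N\ge2$, $\alpha\in(0,1)$ and $p>1$. No growth condition is imposed at the origin. We prove that a solution is determined by a single number, its boundary flux $b=\lim_{|x|\to1^-}u(x)(1-|x|^2)^{-\alpha}$. For $p<\frac{N+2\alpha}{N-2\alpha}$ the flux maps the set of solutions homeomorphically onto an interval $[0,b^*]$. The endpoints correspond to zero and to the bounded positive solution, and all other solutions are singular. For $p\ge\frac{N+2\alpha}{N-2\alpha}$ the only solution is zero.

For $p<\frac N{N-2\alpha}$ we also prove exact multiplicity for $(-\Delta)^\alpha u=u^p+k\delta_0$. There are exactly two nonnegative solutions for $0\le k<k^*$, one for $k=k^*$ and none for $k>k^*$.

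## 1. Introduction

This paper describes the whole set $\mathcal S_p$ of nonnegative classical solutions $u\in L^1(\mathbb R^N)\cap C(\mathbb R^N\setminus\{0\})$ of
$$(-\Delta)^\alpha u=u^p\ \text{ in } B\setminus\{0\},\qquad u=0\ \text{ in }\mathbb R^N\setminus B.\tag{1.1}$$
Here $B$ is the unit ball of $\mathbb R^N$, $N\ge2$, $p>1$, $\alpha\in(0,1)$, and $(-\Delta)^\alpha$ has symbol $|\xi|^{2\alpha}$. We write
$$p_1=\frac N{N-2\alpha},\qquad p_2=\frac{N+2\alpha}{N-2\alpha},\qquad \beta=\frac{2\alpha}{p-1},\qquad\gamma=\frac{N-2\alpha}2 .$$

For $\alpha=1$, the behavior at the singular point was found by Lions [L], Aviles [A], Gidas and Spruck [GS], and Caffarelli, Gidas and Spruck [CGS]. In a ball one can also list all the solutions. They are radial, each is determined by its slope at the boundary, and the Emden–Fowler phase plane shows which slopes occur; see [F, NS].

For $\alpha\in(0,1)$, Chen and Quaas [CQ, Theorem 1.1] proved that every $u\in\mathcal S_p$ belongs to $L^p(B)$ and solves
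$$(-\Delta)^\alpha u=u^p+k\delta_0\ \text{ in }B,\qquad u=0\ \text{ in }\mathbb R^N\setminus B\tag{1.2}$$
for some $k\ge0$, with $k=0$ when $p\ge p_1$. For $p<p_1$ they obtained a threshold $k^*$ below which (1.2) has at least two solutions. Their results hold in all bounded $C^2$ domains containing the origin. The local behavior was then obtained for $p=p_1$ in [WW] and for $p_1<p<p_2$ in [YZ]. For $p=p_2$ see [CJSX] and the recent classification results [JLX, ADK]. Particular singular solutions with $p\ge p_1$ were constructed in [ACGW, CD].

These works do not say how many solutions there are. There is no phase plane, and no uniqueness theorem was available for singular solutions of (1.1). For bounded solutions, uniqueness has been studied for least energy solutions, in dimension one, and near limiting values of the parameters; see [FW, DIS, DMIS].

Put $\rho(x)=1-|x|^2$. Every $u\in\mathcal S_p$ is radial and has a *boundary flux*
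$$b(u)=\lim_{|x|\to1^-}\frac{u(x)}{\rho(x)^\alpha}.$$
We give $\mathcal S_p$ the topology of locally uniform convergence in $\mathbb R^N\setminus\{0\}$. Our classification is the following.

**Theorem 1.1.** *(i) Let $1<p<p_2$. There is $b^*>0$ such that $u\mapsto b(u)$ is a homeomorphism of $\mathcal S_p$ onto $[0,b^*]$. Denote by $u_b$ the solution with flux $b$. Then $u_0=0$, $u_{b^*}$ is the only bounded positive solution, and $u_b(x)\to\infty$ as $x\to0$ for every $b\in(0,b^*)$.*

*(ii) If $p\ge p_2$, then $\mathcal S_p=\{0\}$.*

When $p_1\le p<p_2$, the Dirac mass vanishes for all these solutions, so it cannot tell them apart. When $p<p_1$, the mass $k$ is a function of the flux, and we determine the shape of this function.

**Theorem 1.2.** *Let $1<p<p_1$ and let $k(b)$ be the Dirac mass of $u_b$. Then $k\in C^1([0,b^*])$, $k(0)=k(b^*)=0$, and there is $\hat b\in(0,b^*)$ such that*
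$$k'>0\ \text{ on }[0,\hat b),\qquad k'<0\ \text{ on }(\hat b,b^*].$$
*Hence, with $k^*=k(\hat b)$, problem (1.2) has exactly two nonnegative solutions for $0\le k<k^*$, exactly one for $k=k^*$, and none for $k>k^*$. Among radial functions, $u_b$ has Morse index $0$ for $b\le\hat b$ and $1$ for $b>\hat b$, and it is degenerate only for $b=\hat b$.*

So in the ball the minimal and mountain pass solutions of [CQ] are the only ones. Both theorems rest on a uniqueness principle that holds for general nonlinearities satisfying
$$f\in C^1([0,\infty))\text{ is convex},\qquad f\ge0,\qquad f'>0\text{ on }(0,\infty).\tag{F}$$
Let $\mathbb G$ be the Green operator of $(-\Delta)^\alpha$ in $B$. By a *weak solution for $f$* we mean a function $0\le u\in C(\mathbb R^N\setminus\{0\})$, vanishing outside $B$, such that $f(u)\in L^1(B)$ and
$$u=\mathbb G[f(u)]+k\,\mathbb G[\delta_0]\quad\text{for some }k\ge0 .\tag{1.3}$$
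By [CQ] and interior regularity, the weak solutions for $f(t)=t^p$ are exactly the elements of $\mathcal S_p$.

**Theorem 1.3.** *Assume (F). Two weak solutions for $f$ with the same boundary flux coincide. In particular, they have the same Dirac mass.*

The closest earlier idea is the monotonicity formula of Frank, Lenzmann and Silvestre [FLS]. It shows that a bounded radial solution of a linear equation with a monotone potential vanishes if it vanishes at the origin. A singular solution has no value at the origin, so we start from the boundary instead.

We expand the Green kernel, with positive coefficients, into Green kernels of second order operators. This uses the conformal relation between the ball and hyperbolic space, on which see [LY]. We then test the equation with a weighted primitive of its own right-hand side. For $\alpha=1$ this is a version of the classical Sonin–Pólya argument. The method uses the symmetry of the ball, and we make no claim for other domains.

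Section 2 contains identities for the Green kernel, symmetry and a priori estimates. Theorem 1.3 is proved in Section 3, and Theorems 1.1 and 1.2 in Section 4.

## 2. Preliminary results

Positive constants are denoted by $c,C$. Radial functions are written as functions of $r=|x|$. We put
$$m=\rho^{\alpha-1},\qquad Z=x\cdot\nabla,\qquad S(r)=|\partial B_r| .$$
The Green kernel of $B$ is given by the Boggio–Riesz formula (see [B]):
$$G(x,y)=H\big(|x-y|^2,\rho(x)\rho(y)\big),\qquad H(a,t)=\kappa\int_0^t\tau^{\alpha-1}(a+\tau)^{-N/2}\,d\tau.\tag{2.1}$$
Here $\kappa=\kappa_\alpha>0$ is a constant, and the formula also holds for $\alpha=1$. We have $G(x,y)\le\Gamma_0(x-y)$, where $\Gamma_0(x)=c|x|^{2\alpha-N}$ is the fundamental solution. Consequently
$$\mathbb G[r^{-\tau}]\le Cr^{2\alpha-\tau}\ \ (2\alpha<\tau<N),\qquad \mathbb G[r^{-\tau}]\le C\ \ (\tau<2\alpha).\tag{2.2}$$

We call a measure $\mu=g\,dx+k\delta_0$ *admissible* if $k\in\mathbb R$ and $g\in L^1(B)$ is radial, and is continuous and bounded on $B\setminus B_r$ for each $r>0$.

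**Lemma 2.1.** *Let $\mu$ be admissible and let $G_R$ be the Green kernel of $B_R$. For $0<|x|<R\le1$,*
$$\int_{B_R}G_R(x,y)\,d\mu(y)=2\kappa\int_{|x|}^R t^{3-N-2\alpha}(t^2-|x|^2)^{\alpha-1}M_\mu(t)\,dt,\tag{2.3}$$
*where $M_\mu(t)=\int_{B_t}(t^2-|y|^2)^{\alpha-1}d\mu$. In particular,*
$$b(\mathbb G[\mu])=\frac\kappa\alpha\int_Bm\,d\mu .\tag{2.4}$$

*Proof.* By scaling, $G_t(x,y)=H\big(|x-y|^2,\,t^{-2}(t^2-|x|^2)(t^2-|y|^2)\big)$. Hence
$$\partial_tG_t=2\kappa\,t^{3-N-2\alpha}(t^2-|x|^2)^{\alpha-1}(t^2-|y|^2)^{\alpha-1}\,\frac{1-|x|^2|y|^2t^{-4}}{(1-2x\cdot y\,t^{-2}+|x|^2|y|^2t^{-4})^{N/2}} .$$
The last factor is a Poisson kernel, with mean one over each sphere $|y|=\text{const}$. Integrating in $t$ gives (2.3). Since $M_\mu$ is continuous near $t=1$, (2.4) follows. $\square$

The next lemma uses moving planes and moving spheres in integral form. The kernel inequalities are of the type found in [BGW].

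**Lemma 2.2.** *Assume (F) and let $u\not\equiv0$ be a weak solution for $f$. Then $u$ is positive in $B$, radial and nonincreasing in $r$. If $f(t)=t^p$ with $p\ge p_2$, then $r^\gamma u$ is nonincreasing too.*

*Proof.* Positivity follows from (1.3). For $\lambda\in(0,1)$ let $\Sigma=B\cap\{x_1>\lambda\}$, and let $x'$ be the reflection of $x$ in $\{x_1=\lambda\}$. The function $H$ decreases in $a$ and increases in $t$, and $\partial_tH$ decreases in $a$. For $x,y\in\Sigma$ we have $\rho(x')>\rho(x)$ and $|x'-y|>|x-y|$. Therefore
$$K(x,y):=G(x',y')-G(x,y')>0,\qquad K(x,y)\ge G(x,y)-G(x',y).$$
Also $G(x',y)>G(x,y)$ for $y\in B\setminus(\Sigma\cup\Sigma')$, which is a set of positive measure. The Dirac mass contributes with a favorable sign, so
$$u(x')-u(x)>\int_\Sigma K(x,y)\,[f(u(y'))-f(u(y))]\,dy\qquad(x\in\Sigma).\tag{2.5}$$

Put $e(x)=(u(x)-u(x'))_+$. As $u$ is bounded on $\Sigma$, (2.5) gives
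$$\sup_\Sigma e\le C\,|\{e>0\}|^{2\alpha/N}\sup_\Sigma e,$$
with $C$ uniform for $\lambda$ away from $0$. Thus $e=0$ whenever $|\{e>0\}|$ is small, and in particular for $\lambda$ near $1$.

The set of $\lambda$ for which $e=0$ is closed in $(0,1)$. At such a $\lambda$, (2.5) gives $u(x')>u(x)$ in $\Sigma$. Hence $|\{e>0\}|$ is small for nearby values of $\lambda$, and the set is open. It is therefore all of $(0,1)$. Since the direction was arbitrary, the first assertion follows.

Now let $p\ge p_2$, so that $k=0$, and put $v=r^\gamma u$. By the homogeneity of $H$,
$$v(x)=\int_BH\Big(\frac{|x-y|^2}{|x||y|},\frac{\rho(x)}{|x|}\frac{\rho(y)}{|y|}\Big)\,|y|^{N-\gamma(p+1)}v(y)^p\,\frac{dy}{|y|^N}.$$
Take $\Sigma=\{\lambda<|x|<1\}$ and $x'=\lambda^2x/|x|^2$. This inversion preserves $|x-y|^2/(|x||y|)$ and $dy/|y|^N$. The functions $\rho/r$ and $r^{N-\gamma(p+1)}$ are nonincreasing. The same kernel inequalities hold, and the same argument gives $v(x')\ge v(x)$ for all $\lambda$. $\square$

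**Lemma 2.3.** *Assume (F) and $f(0)=0$. Let $u$ be a weak solution, $g=f(u)$ and $b=b(u)$. Then $Zg\in L^1(B)$ and*
$$Zu=\mathbb G[Zg+2\alpha g]+(2\alpha-N)k\,\mathbb G[\delta_0]-2\alpha b\,m .\tag{2.6}$$
*If $f(t)=t^p$, then $z=Zu+\beta u$ and $V=pu^{p-1}$ satisfy $Vz\in L^1(B)$ and*
$$z=\mathbb G[Vz]+(\beta+2\alpha-N)k\,\mathbb G[\delta_0]-2\alpha b\,m .\tag{2.7}$$

*Proof.* Interior regularity gives $u\in C^1(B\setminus\{0\})$. The function $g$ is nonincreasing and vanishes on $\partial B$, so $\int|Zg|=N\int g$. Hence $R\mapsto g(R\,\cdot)$ is differentiable in $L^1$.

For $R>1$ put $\mu_R=R^{2\alpha}g(R\,\cdot)\,dx+R^{2\alpha-N}k\delta_0$. By scaling and (2.3), for $|x|<1/R$,
$$u(Rx)=\mathbb G[\mu_R](x)-2\kappa\int_{1/R}^1t^{3-N-2\alpha}(t^2-|x|^2)^{\alpha-1}M_{\mu_R}(t)\,dt .$$
As $R\to1$, $M_{\mu_R}(t)\to\alpha b/\kappa$ uniformly for $t\in[1/R,1]$. Differentiating at $R=1$ gives (2.6). Since $2\alpha+\beta=p\beta$, (2.7) follows. $\square$

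We shall approximate $f_\infty(t)=t_+^p$ by the convex functions
$$f_M(t)=t_+^p\ \ (t\le M),\qquad f_M(t)=M^p+pM^{p-1}(t-M)\ \ (t\ge M).$$
They satisfy $f_M\le f_\infty$ and $tf_M'\le pf_M$. We call $M$ *regular* if $M<\infty$, or if $M=\infty$ and $p<p_1$. In that case
$$0\le f_M'(t)\le C_M|t|^{\sigma-1}\quad\text{for some }\sigma\in(1,p_1).\tag{2.8}$$

**Lemma 2.4.** *There are $M_0$ and $C$, depending only on $N,\alpha,p$, such that the following hold for $M_0\le M\le\infty$.*

*(i) Every weak solution for $f_M$ satisfies $\int_Bf_M(u)+k+b(u)\le C$ and $u\le Cr^{2\alpha-N}$. If $M=\infty$, then also $u\le Cr^{-\beta}$.*

*(ii) Let $u_n$ be weak solutions for $f_{M_n}$, with $M_n\to M$. Then a subsequence converges locally uniformly in $\mathbb R^N\setminus\{0\}$ to a weak solution $u$ for $f_M$, and $b(u_n)\to b(u)$ along it.*

*(iii) If $p<p_2$, $M$ is regular and $k=0$, then $u\le M_0$. So $u$ is a bounded solution of (1.1).*

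*Proof.* (i) Let $\mu=f_M(u)\,dx+k\delta_0$. For $r\le\frac12$, monotonicity gives
$$u(r)\ge cr^{2\alpha-N}\mu(B_r)\ge cr^{2\alpha}f_M(u(r)).$$
For $M=\infty$ this yields $u\le Cr^{-\beta}$. Since $f_M(t)/t$ is nondecreasing, it also gives $u(\frac12)\le C$ for all large $M$. This bounds $\mu(B)$ and $b(u)$. Finally,
$$|B_r|\,u(r)\le\int_{B_r}u\le Cr^{2\alpha}\mu(B).$$

(ii) By (i), the measures $\mu_n$ are bounded, and their densities are uniformly bounded away from the origin. So the $u_n$ are equicontinuous there. Along a subsequence, $u_n\to u$ and $\mu_n\rightharpoonup f_M(u)\,dx+k\delta_0$ with $k\ge0$. We can now pass to the limit in (1.3) and (2.4).

(iii) Starting from $u\le Cr^{2\alpha-N}$, finitely many applications of (2.2) and (2.8) show that $u$ is bounded. Let $F$ be the primitive of $f_M$ with $F(0)=0$. Multiplying (2.6) by $g$ gives the Pohozaev identity of [RS]:
$$2N\int_BF(u)-(N-2\alpha)\int_Bug=\frac{2\alpha^2}\kappa b^2 .$$
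Since $tf_M\le(p+1)F$ and $p<p_2$, we get $\int ug\le C$, uniformly in $M$. By the Cauchy–Schwarz inequality for the positive operator $\mathbb G$,
$$\Big(\int_{B_r}u\Big)^2\le\int_Bug\int_{B_r}\mathbb G[\chi_{B_r}]\le Cr^{N+2\alpha}.$$
Thus $u\le Cr^{-\gamma}$. We have $f_M\le f_\infty$, $p\gamma<N$ and $\gamma<\beta$. Iterating (2.2) therefore bounds $u$ independently of $M$. Enlarging $M_0$ finishes the proof. $\square$

## 3. Isolated singularities and the boundary flux

Put $q=4\rho^{-2}$ and $h=N/2$.

**Lemma 3.1.** *There are constants $c_j>0$ and symmetric, rotation invariant kernels $\mathcal G_j$ such that*
$$G(x,y)=m(x)m(y)\sum_{j\ge0}c_j\,\mathcal G_j(x,y)\qquad(x\ne y).\tag{3.1}$$
*Here $\mathcal G_0$ is the Green kernel of $-\Delta$ in $B$, $0<\mathcal G_j\le\mathcal G_0$, and*
$$\big(-\Delta_x+j(j+1)q\big)\mathcal G_j=\delta_y,\qquad \mathcal G_j\le C_j\frac{(\rho(x)\rho(y))^{j+1}}{|x-y|^{N+2j}} .\tag{3.2}$$

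*Proof.* Let $Y=|x-y|^2/(\rho(x)\rho(y))$. By (2.1),
$$G=\kappa_\alpha(\rho(x)\rho(y))^{\alpha-h}\int_0^1t^{\alpha-1}(Y+t)^{-h}\,dt .$$
Let $P_j(t)=\frac1{j!}\frac{d^j}{dt^j}(t(1-t))^j$ be the Legendre polynomials on $[0,1]$. They satisfy $|P_j|\le1=P_j(0)$. Define
$$R_j(Y)=\int_0^1P_j(t)(Y+t)^{-h}dt,\qquad\mathcal G_j=\kappa_1(\rho(x)\rho(y))^{1-h}R_j(Y),$$
$$c_j=\frac{\kappa_\alpha}{\kappa_1}(2j+1)\int_0^1t^{\alpha-1}P_j(t)\,dt .$$
The Legendre series of $(Y+t)^{-h}$ converges uniformly on $[0,1]$, which gives (3.1).

For $\psi=t^{\alpha-1}$ and for $\psi=(Y+t)^{-h}$, integration by parts yields
$$\int_0^1P_j\psi\,dt=\frac{(-1)^j}{j!}\int_0^1(t(1-t))^j\psi^{(j)}dt>0 .$$
So $c_j>0$ and $0<R_j\le C_jY^{-h-j}$. Clearly $R_j\le R_0$, and $\mathcal G_0$ is (2.1) with $\alpha=1$.

It remains to check the equation. We have $Y=\sinh^2(d/2)$, where $d$ is the distance in the hyperbolic metric $q\,dx^2$. On functions of $Y$ the hyperbolic Laplacian is
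$$\Delta_{\mathbb H}=Y(1+Y)\partial_Y^2+h(2Y+1)\partial_Y .$$
Direct differentiation gives
$$\big(\Delta_{\mathbb H}+h(h-1)\big)(Y+t)^{-h}=-\partial_t\big(t(1-t)\,\partial_t(Y+t)^{-h}\big).$$
Legendre's equation then implies $(\Delta_{\mathbb H}+h(h-1))R_j=j(j+1)R_j$ for $Y>0$. The conformal covariance identity
$$\Delta(\rho^{1-h}\psi)=q\rho^{1-h}\big(\Delta_{\mathbb H}+h(h-1)\big)\psi$$
gives the equation in (3.2) for $x\ne y$. Finally, $R_j/R_0\to1$ as $Y\to0$. So $\mathcal G_j$ has the same pole as $\mathcal G_0$. $\square$

The following inequality is the main step.

**Proposition 3.1.** *Let $\mu\ne0$ be admissible with $\int_Bm\,d\mu=0$, and put $\eta(r)=\int_{B_r}m\,d\mu$. Then*
$$\int_B\frac{\mathbb G[\mu]}m\,\eta\,q\,dx>0,$$
*and the integral converges absolutely.*

*Proof.* Let $\nu=m\mu$ and $\phi_j=\int\mathcal G_j(\cdot,y)\,d\nu(y)$. Then
$$\frac{\mathbb G[\mu]}m=\sum_jc_j\phi_j,\qquad\sum_jc_j|\phi_j|\le\frac{\mathbb G[|\mu|]}m .$$
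The last function is integrable, and it is $O(\rho)$ near $\partial B$ by Lemma 2.1. Since $\nu(B)=0$, we have $\eta=O(\rho^\alpha)$. So the integral converges absolutely and can be computed term by term.

We claim that
$$\phi_j=o(\rho)\quad\text{as }r\to1.\tag{3.3}$$
For $r\ge\frac12$, the spherical means of the kernels satisfy
$$0<\overline{\mathcal G}_j(r,t)\le\overline{\mathcal G}_0(r,t)=\int_{\max(r,t)}^1\frac{d\tau}{S(\tau)}\le C\rho(r).$$
Fix $t<1$ and let $r\to1$. For $j\ge1$, the quotient $\overline{\mathcal G}_j(r,t)/\rho(r)$ tends to $0$ by (3.2). For $j=0$ it tends to a constant independent of $t$, and $\nu(B)=0$. Dominated convergence proves (3.3).

Put $\Psi_j(r)=\int_{B_r}q\phi_j$. Integrating the equation in (3.2) over $B_r$ gives
$$\eta=-S\phi_j'+j(j+1)\Psi_j .$$
Since $\Psi_j'=Sq\phi_j$, we obtain for $0<\varepsilon<R<1$
$$2\int_\varepsilon^R\phi_j\eta\,qS\,dr=\int_\varepsilon^R(qS^2)'\phi_j^2\,dr+\Big[j(j+1)\Psi_j^2-qS^2\phi_j^2\Big]_\varepsilon^R .$$
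As $\varepsilon\to0$, $\Psi_j(\varepsilon)\to0$. As $R\to1$, $q\phi_j^2\to0$ by (3.3). The other two boundary terms are nonnegative. Hence
$$2\int_B\phi_j\eta\,q\,dx\ge\int_0^1(qS^2)'\phi_j^2\,dr\ge0,$$
because $(qS^2)'>0$. For $j=0$ the last inequality is strict, since $-\Delta\phi_0=\nu\neq0$. Multiplying by $c_j$ and summing completes the proof. $\square$

**Proposition 3.2.** *Let $V$ be radial, continuous and nonincreasing on $(0,1)$, and either positive or identically zero. Let $\ell\in\mathbb R$. Suppose that $\mu=Vw\,dx+\ell\delta_0$ is admissible, $w=\mathbb G[\mu]$ and $b(w)=0$. Then $w=0$ and $\ell=0$.*

*Proof.* If $V\equiv0$, this follows from (2.4). Let $V>0$. By (2.4), $\int m\,d\mu=0$. Put $\phi=w/m$ and $\widetilde V=\rho^{2\alpha}V/4$, and let $\eta$ be as in Proposition 3.1. Then $\eta'=Sq\widetilde V\phi$, and $1/\widetilde V$ is nondecreasing. Therefore
$$2\int_\varepsilon^R\phi\,\eta\,qS\,dr=\int_\varepsilon^R\frac{(\eta^2)'}{\widetilde V}\,dr=\Big[\frac{\eta^2}{\widetilde V}\Big]_\varepsilon^R-\int_\varepsilon^R\eta^2\,d\Big(\frac1{\widetilde V}\Big)\le\frac{\eta(R)^2}{\widetilde V(R)} .$$
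Near $\partial B$ we have $|w|\le C\rho^\alpha$, so
$$|\eta(R)|\le V(R)\int_{B\setminus B_R}m|w|\le C\widetilde V(R).$$
Thus $\eta(R)^2/\widetilde V(R)\le C\widetilde V(R)\to0$ as $R\to1$, and $\int_B\phi\,\eta\,q\,dx\le0$. Proposition 3.1 forces $\mu=0$. $\square$

**Proof of Theorem 1.3.** Let $u_1,u_2$ be weak solutions with the same flux, not both zero. By Lemma 2.2 and (F), the function
$$V=\int_0^1f'\big(tu_1+(1-t)u_2\big)\,dt$$
is positive, continuous and nonincreasing. The difference $w=u_1-u_2$ satisfies $w=\mathbb G[Vw]+(k_1-k_2)\mathbb G[\delta_0]$ and $b(w)=0$. Proposition 3.2 gives $w=0$ and $k_1=k_2$. $\square$

## 4. Existence and multiplicity of solutions

### 4.1. The curve of solutions with a Dirac mass

In this subsection $p<p_2$, and $f=f_M$ with $M\ge M_0$ regular. Let $X_\tau$ be the Banach space of radial functions $u\in C(\overline B\setminus\{0\})$ with $\sup r^\tau|u|<\infty$, and put $X=X_{N-2\alpha}$. With $\sigma$ as in (2.8), fix $\tau$ such that
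$$\max\{2\alpha,\sigma(N-2\alpha)\}<\tau<N .$$
Then $u\mapsto f(u)$ is $C^1$ from $X$ to $X_\tau$. The operator $\mathbb G:X_\tau\to X$ is compact, by (2.2) and equicontinuity away from the origin.

**Proposition 4.1.** *Problem (1.1) has exactly one bounded positive solution. Let $b^*$ be its flux. The weak solutions for $f$ form a $C^1$ curve $[0,b^*]\ni b\mapsto(u_b^M,k(b))\in X\times\mathbb R$, parametrized by the flux. Moreover $k>0$ on $(0,b^*)$, $k(0)=k(b^*)=0$, and $k'(0)>0>k'(b^*)$.*

*Proof.* Consider the $C^1$ map of $X\times\mathbb R$ into itself
$$\Phi(u,k)=\Big(u-\mathbb G[f(u)]-k\,\mathbb G[\delta_0],\ \frac\kappa\alpha\Big(\int_Bmf(u)+k\Big)\Big).$$
The weak solutions with flux $b$ are the solutions of $\Phi(u,k)=(0,b)$ with $k\ge0$. The derivative of $\Phi$ is a compact perturbation of an isomorphism. At a weak solution it is injective by Proposition 3.2, hence invertible. So through each weak solution passes a local $C^1$ curve of solutions of $\Phi=(0,b)$, parametrized by $b$.

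Let $I$ be the set of fluxes of weak solutions. It contains $0$ and is compact by Lemma 2.4. Suppose $b_n\to b_0$ in $I$. By Lemma 2.4 and Theorem 1.3, the corresponding solutions converge locally uniformly away from the origin. Then $f(u_n)$ converges in $X_\tau$, and so $(u_n,k_n)$ converges in $X\times\mathbb R$. Hence, near $b_0$, the set $I$ is exactly the part of the local curve where $k(b)\ge0$. There are three cases.

- If $k(b_0)>0$, then $b_0$ is interior to $I$.
- If $b_0=0$, then $k'(0)=\alpha/\kappa>0$, and $I$ contains a right neighborhood of $0$.
- If $b_0>0$ and $k(b_0)=0$, we claim that $k'(b_0)<0$.

In the last case $u$ is a bounded positive solution of (1.1), by Lemma 2.4(iii). It is smooth in $B$, and $f'(u)=V=pu^{p-1}$. The derivative $w=\partial_bu$ satisfies
$$w=\mathbb G[\mu],\qquad\mu=Vw\,dx+k'(b_0)\delta_0,\qquad b(w)=1 .$$
Integrate (2.7) against $\mu$. By the symmetry of $G$, (2.4), and $z(0)=\beta u(0)$,
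$$k'(b_0)\,\beta u(0)=-\frac{2\alpha^2}\kappa b_0<0 .$$
This proves the claim. So near such a point, $I$ is a left neighborhood of $b_0$.

Thus every positive point of $I$ has a left neighborhood in $I$. Since $I$ is compact, $I=[0,b^*]$ for some $b^*>0$, and $k$ vanishes only at the endpoints. Any bounded positive solution of (1.1) is a weak solution for $f_M$ with $k=0$ when $M$ is large. Hence there is exactly one such solution, and $b^*$ does not depend on $M$. $\square$

For $p<p_1$ we may take $M=\infty$. This proves Theorem 1.1(i) in that range.

### 4.2. Stability and exact multiplicity

**Proof of Theorem 1.2.** For $b\in(0,b^*]$ put $V=pu_b^{p-1}$. Then $V\le Cr^{-(p-1)(N-2\alpha)}$, and $(p-1)(N-2\alpha)<2\alpha$. So $V^{1/2}\mathbb GV^{1/2}$ is a compact positive operator on radial $L^2$ functions. It depends continuously on $b$ in norm, by the Sobolev inequality and dominated convergence, and it tends to $0$ as $b\to0$.

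Let $0<\lambda_1(b)<\lambda_2(b)\le\dots$ be the radial eigenvalues of $\varphi=\lambda\mathbb G[V\varphi]$. They are continuous in $b$, and $\lambda_2(b)\to\infty$ as $b\to0$. The eigenfunctions are continuous on $\overline B$, and the first one is positive in $B$. The radial Morse index of $u_b$ is the number of eigenvalues less than $1$.

*Step 1. Signs of the eigenfunctions at the origin.* By Proposition 3.2 and the Fredholm alternative, for every $\lambda\ge0$ there is a unique pair $(w_\lambda,D(\lambda))\in X\times\mathbb R$ with
$$w_\lambda=\lambda\mathbb G[Vw_\lambda]+D(\lambda)\mathbb G[\delta_0],\qquad b(w_\lambda)=1 .\tag{4.1}$$
It depends smoothly on $\lambda$. Moreover $D(0)>0$ and $D(1)=k'(b)$.

Every radial eigenfunction has nonzero flux by Proposition 3.2, so it is a multiple of some $w_\lambda$. Conversely, if $D(\lambda)=0$, then $w_\lambda$ is bounded by (2.2) and is an eigenfunction. So the eigenvalues are simple, and they are exactly the zeros of $D$.

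At such a zero, differentiate (4.1) in $\lambda$ and integrate against $\lambda Vw_\lambda$. This gives
$$D'(\lambda)\,w_\lambda(0)=-\int_BVw_\lambda^2<0 .$$
Hence the zeros of $D$ are simple, and $D'(\lambda_1)<0<D'(\lambda_2)$. In particular,
$$w_{\lambda_2}(0)<0 .\tag{4.2}$$

*Step 2. We have $\lambda_2(b)>1$ for all $b$.* Suppose that $1$ is an eigenvalue, and let $w$ be the solution of (4.1) with $\lambda=1$. Integrating (2.7) against $Vw$ gives
$$(\beta+2\alpha-N)\,k(b)\,w(0)=\frac{2\alpha^2}\kappa b>0 .$$
Since $p<p_1$, we have $\beta>N-2\alpha$, and so $w(0)>0$. By (4.2), $\lambda_2(b)\ne1$ for every $b$. The claim follows by continuity from small $b$.

Consequently $k'(b)=D(1)$ has the sign of $\lambda_1(b)-1$.

*Step 3. There is only one critical point.* Suppose $k'(b)=0$. Then there is $\varphi>0$ with $\varphi=\mathbb G[V\varphi]$. For $\tilde b\ne b$ put
$$E=u_{\tilde b}^p-u_b^p-V(u_{\tilde b}-u_b).$$
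By strict convexity, $E\ge0$ and $E\not\equiv0$. Integrating the equation for $u_{\tilde b}-u_b$ against $V\varphi$ yields
$$\big(k(b)-k(\tilde b)\big)\varphi(0)=\int_BE\varphi>0 .$$
So every critical point of $k$ is a strict global maximum. Since $k'(0)>0>k'(b^*)$, there is exactly one critical point $\hat b$. The statements on the Morse index and on degeneracy follow from Step 2. $\square$

### 4.3. Singular solutions without a Dirac mass

Let $p_1\le p<p_2$. Fix $b\in[0,b^*]$ and let $M\to\infty$ in Proposition 4.1. By Lemma 2.4(ii) we obtain an element of $\mathcal S_p$ with flux $b$. It remains to exclude fluxes larger than $b^*$.

For this we use the known local behavior. If $u\in\mathcal S_p$ is unbounded, then as $r\to0$,
$$r^\beta u\to A>0\qquad\text{if }p_1<p<p_2\quad\text{[YZ]},\tag{4.3}$$
$$c\le r^{N-2\alpha}|\log r|^{\frac1{p-1}}\,u\le C\qquad\text{if }p=p_1\quad\text{[WW]}.\tag{4.4}$$

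We also use Krein's theorem [K]. Let $K\in L^1(\mathbb R)$ and $W_K\phi(t)=\int_0^\infty K(t-\tau)\phi(\tau)\,d\tau$. Then $I-W_K$ is Fredholm on $C_b([0,\infty))$ provided that $\widehat K(\xi)=\int K(t)e^{i\xi t}dt\ne1$ for all real $\xi$.

**Lemma 4.1.** *Let $u\in\mathcal S_p$ be unbounded and put $\omega=1+u$. Define $T\phi=\omega^{-1}\mathbb G[u^{p-1}\omega\phi]$ on bounded continuous functions of $r\in(0,1]$. Then $I-pT$ is Fredholm of index $1$.*

*Proof.* The operator $T$ is bounded, because $\mathbb G[\omega^p]\le C\omega$. Its kernel, viewed as a function of $r$ with values in $L^1(B)$, is continuous. Suppose that $W$ is another operator with this property, and that the $L^1$ distance between the two kernels tends to $0$ as $r\to0$. Then $T-W$ is compact, by the Arzelà–Ascoli theorem. We find such a $W$ in each case.

*The case $p=p_1$.* Let $J(r)=\int_{B_r}u^p$ and
$$W\phi(r)=\frac1{J(r)}\int_{B_r}u^p\phi .$$
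By (4.4), $J(r)$ is comparable to $|\log r|^{-1/(p-1)}$. For fixed $\delta\in(0,\frac12)$ and $|x|=r\to0$,
$$\int_{|y|>\delta r}G(x,y)\,\omega^p\,dy\le C_\delta r^{2\alpha-N}|\log r|^{-\frac p{p-1}}=o(u(r)),\qquad J(r)-J(\delta r)=o(J(r)).$$
For $|y|<\delta r$ we have $G(x,y)=\Gamma_0(x)(1+O(\delta)+o(1))$ and $\omega(y)=u(y)(1+o(1))$. Inserting this in $u=\mathbb G[u^p]$ gives $u\sim\Gamma_0J$. Hence the distance between the kernels of $T$ and $W$ has upper limit $O(\delta)$ for every $\delta$, and so it tends to $0$.

In the variable $t=\log(J(1)/J(r))$ we have $W=W_{K_0}$, where
$$K_0(t)=e^t\chi_{\{t<0\}},\qquad\widehat K_0(\xi)=\frac1{1+i\xi}.$$
With $\psi=W\phi$, the equation $(I-pW)\phi=g$ is equivalent to
$$\phi=g+p\psi,\qquad\psi'=-(p-1)\psi-g .$$
For bounded $g$, every solution of this differential equation is bounded on $[0,\infty)$. So $I-pW$ is onto, with a one-dimensional kernel.

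*The case $p_1<p<p_2$.* Here $\gamma<\beta<N-2\alpha$. Let
$$W\phi(x)=A^{p-1}|x|^\beta\int_B\Gamma_0(x-y)|y|^{-\beta-2\alpha}\phi(y)\,dy .$$
Substitute $y=|x|y'$. By (4.3) and dominated convergence, the distance between the kernels tends to $0$. In the variable $t=-\log r$ we have $W=W_K$ with $K\in L^1$. Also $\widehat K(0)=1$, because $\mathbb G[u^p]/\omega\to1$.

Put $\zeta=\beta-\gamma-i\xi$ and $\gamma_j=\gamma+2j$. The formula for the Riesz potential of a power, and the product formula for the Gamma function, give
$$\widehat K(\xi)=c\,\frac{\Gamma(\frac{\gamma+\zeta}2)\,\Gamma(\frac{\gamma-\zeta}2)}{\Gamma(\alpha+\frac{\gamma+\zeta}2)\,\Gamma(\alpha+\frac{\gamma-\zeta}2)}=c'\prod_{j\ge0}\frac{1-\zeta^2/(\gamma_j+2\alpha)^2}{1-\zeta^2/\gamma_j^2},\qquad c,c'>0 .$$
For $\xi>0$ we have $\operatorname{Im}\zeta^2<0$. So $\arg(a^2-\zeta^2)$ lies in $(0,\pi)$ and decreases in $a>0$. Since $\gamma_j<\gamma_j+2\alpha<\gamma_{j+1}$, the argument of the product lies in $(-\pi,0)$. Thus $\operatorname{Im}\widehat K(\xi)<0$ for $\xi>0$.

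The same is true of $\widehat K_0$. Hence the transform of every convex combination of $pK$ and $pK_0$ equals $p$ at $\xi=0$ and is not real elsewhere. By Krein's theorem and the homotopy invariance of the index, $I-pW_K$ has the same index as $I-pW_{K_0}$, namely $1$. $\square$

**Proof of Theorem 1.1(i) for $p_1\le p<p_2$.** Let $u\in\mathcal S_p$ be unbounded. Let $Y$ be the Banach space of radial functions $w$ such that $w/\omega$ is bounded and continuous on $(0,1]$. The map
$$Y\ni w\longmapsto\Big(w-\mathbb G[(u+w)_+^p-u^p],\ \frac\kappa\alpha\int_Bm\,(u+w)_+^p\Big)\in Y\times\mathbb R$$
is $C^1$. Its derivative at $0$ has index $0$ by Lemma 4.1, and it is injective by Proposition 3.2. So the image of the map contains $(0,b)$ for every $b$ near $b(u)$. For such $b$, the function $u+w=\mathbb G[(u+w)_+^p]$ belongs to $\mathcal S_p$ and has flux $b$.

Thus the flux of an unbounded solution is an interior point of $b(\mathcal S_p)$. By Lemma 2.4, $\mathcal S_p$ is compact and $b$ is continuous. The largest flux is therefore attained at a bounded solution, and it equals $b^*$ by Proposition 4.1. Hence $b(\mathcal S_p)=[0,b^*]$.

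By Theorem 1.3, $b$ is injective, so it is a homeomorphism. For $0<b<b^*$ the solution is unbounded by Proposition 4.1. Being radial and nonincreasing, it tends to $\infty$ at the origin. $\square$

### 4.4. Nonexistence

**Proof of Theorem 1.1(ii).** Suppose $p\ge p_2$ and $0\not\equiv u\in\mathcal S_p$. By Lemma 2.2, $v=r^\gamma u$ is positive and nonincreasing. By Lemma 2.4(i), $v\le Cr^{\gamma-\beta}$. If $p>p_2$, then $\gamma>\beta$, and this is a contradiction.

If $p=p_2$, then $\beta=\gamma$ and $v$ has a finite limit $v(0)$. The function $y=-z=-r^{1-\gamma}v'$ is nonnegative. By (2.7),
$$y=\mathbb G[pu^{p-1}y]+2\alpha b\,m,\qquad b=b(u)>0 .$$
Since $\gamma(p+1)=N$,
$$\int_Bu^py=S(1)\,\frac{v(0)^{p+1}}{p+1}<\infty .$$
Multiplying the equation for $y$ by $u^p$ and using $\mathbb G[u^p]=u$, we get
$$(1-p)\int_Bu^py=2\alpha b\int_Bm\,u^p>0 .$$
This is impossible, because $p>1$ and $y\ge0$. $\square$

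## References

[ADK] J. H. Andrade, A. DelaTorre, T. König, J. Ratzkin, J. Wei, H. Yang, Classification of Delaunay-type solutions to higher-order fractional Yamabe equations, arXiv:2612.27151.

[ACGW] W. Ao, H. Chan, M. d. M. González, J. Wei, Existence of positive weak solutions for fractional Lane–Emden equations with prescribed singular sets, Calc. Var. Partial Differential Equations 57 (2018).

[A] P. Aviles, Local behavior of solutions of some elliptic equations, Comm. Math. Phys. 108 (1987).

[BGW] E. Berchio, F. Gazzola, T. Weth, Radial symmetry of positive solutions to nonlinear polyharmonic Dirichlet problems, J. Reine Angew. Math. 620 (2008).

[B] C. Bucur, Some observations on the Green function for the ball in the fractional Laplace framework, Commun. Pure Appl. Anal. 15 (2016).

[CGS] L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, Comm. Pure Appl. Math. 42 (1989).

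[CJSX] L. Caffarelli, T. Jin, Y. Sire, J. Xiong, Local analysis of solutions of fractional semi-linear elliptic equations with isolated singularities, Arch. Ration. Mech. Anal. 213 (2014).

[CD] H. Chan, A. DelaTorre, From fractional Lane–Emden–Serrin equation—existence, multiplicity and local behaviors via classical ODE—to fractional Yamabe metrics with singularity of "maximal" dimension, Trans. Amer. Math. Soc.

[CQ] H. Chen, A. Quaas, Classification of isolated singularities of nonnegative solutions to fractional semi-linear elliptic equations and the existence results, J. London Math. Soc. 97 (2018).

[DMIS] F. De Marchis, I. Ianni, A. Saldaña, Asymptotic analysis and uniqueness of positive solutions to slightly subcritical fractional problems in symmetric domains, arXiv:2611.28503.

[DIS] A. Dieb, I. Ianni, A. Saldaña, Uniqueness and nondegeneracy for Dirichlet fractional problems in bounded domains via asymptotic methods, Nonlinear Anal. 236 (2023).

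[FW] M. M. Fall, T. Weth, Nondegeneracy properties and uniqueness of positive solutions to a class of fractional semilinear equations (2023), and Second radial eigenfunctions to a fractional Dirichlet problem and uniqueness for a semilinear equation (2024), arXiv preprints.

[F] R. H. Fowler, Further studies of Emden's and similar differential equations, Quart. J. Math. 2 (1931).

[FLS] R. L. Frank, E. Lenzmann, L. Silvestre, Uniqueness of radial solutions for the fractional Laplacian, Comm. Pure Appl. Math. 69 (2016).

[GS] B. Gidas, J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, Comm. Pure Appl. Math. 34 (1981).

[JLX] T. Jin, Y. Liao, J. Xiong, Classification and asymptotics for the boundary Yamabe equation with an isolated singularity, arXiv:2611.07636.

[K] M. G. Krein, Integral equations on a half-line with kernel depending upon the difference of the arguments, Amer. Math. Soc. Transl. (2) 22 (1962).

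[L] P.-L. Lions, Isolated singularities in semilinear problems, J. Differential Equations 38 (1980).

[LY] G. Lu, Q. Yang, Explicit formulas of GJMS operators on hyperbolic spaces and sharp fractional Poincaré–Sobolev and Hardy–Sobolev–Maz'ya inequalities, arXiv preprint (2023).

[NS] W.-M. Ni, P. Sacks, Singular behavior in nonlinear parabolic equations, Trans. Amer. Math. Soc. 287 (1985).

[RS] X. Ros-Oton, J. Serra, The Pohozaev identity for the fractional Laplacian, Arch. Ration. Mech. Anal. 213 (2014).

[WW] J. Wei, K. Wu, Local behavior of solutions to a fractional equation with isolated singularity and critical Serrin exponent, Discrete Contin. Dyn. Syst. 42 (2022).

[YZ] H. Yang, W. Zou, Exact asymptotic behavior of singular positive solutions of fractional semi-linear elliptic equations, Proc. Amer. Math. Soc. 147 (2019).
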